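\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ff}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rd}[1]{\langle #1\rangle}

\begin{document}

\title[Intersecting families with covering number $k$]{The sharp exponent for the size of a $k$-uniform intersecting family with covering number $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $r(k)$ for the largest size of a $k$-uniform intersecting family that has covering number $k$. Erd\H{o}s and Lov\'asz showed that $r(k)\le k^k$. Zakharov lowered this to $k^k\exp(-k^{1/2+o(1)})$, and Frankl, Wang, Yang, and Zhang showed that $r(k)\ge k^k\exp(-50\sqrt{k\ln k})$. We prove that
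$r(k)=k^k\exp\bigl(-(1+o(1))\sqrt{2k\log_2\log_2k}\bigr)$.
\end{abstract}
\maketitle

\section{Introduction}

Consider a finite family $\ff$ of $k$-element sets, called edges. It is intersecting if no two edges are disjoint. A cover of $\ff$ is a set that meets every edge, and the covering number $\tau(\ff)$ is the least size of a cover. Our subject is the function
\[
r(k):=\max\{|\ff| : \ff\text{ is a $k$-uniform intersecting family with }\tau(\ff)=k\}.
\]

Its study goes back to Erd\H{o}s and Lov\'asz \cite{EL}, who showed in 1975 that
\[
\lfloor (e-1)k!\rfloor\le r(k)\le k^k .
\]
Frankl, Ota, and Tokushige \cite{FOT} raised the lower bound to $(k/2)^{k-1}$. After work of Tuza \cite{Tu} and Cherkashin \cite{Ch}, Arman and Retter \cite{AR} obtained $r(k)\le(1+o(1))k^{k-1}$, and Frankl \cite{Fr} obtained $r(k)\le k^k\exp(-ck^{1/4})$. The best bounds in the literature, due to Frankl, Wang, Yang, and Zhang \cite{FWYZ} and to Zakharov \cite{Za} respectively, are
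\[
k^k\exp\bigl(-50\sqrt{k\ln k}\bigr)\le r(k)\le k^k\exp\bigl(-k^{1/2+o(1)}\bigr).
\]

We determine the exponent asymptotically, including its leading constant. Throughout, $\log$ is the logarithm to base $2$ and
\[
\Lambda:=\log\log k .
\]
The result rests on two lemmas. The first is the upper bound.

\begin{lemma}\label{lem:upper}
Every $k$-uniform intersecting family $\ff$ with $\tau(\ff)=k$ satisfies
\[
|\ff|\le k^k\exp\bigl(-(1-o(1))\sqrt{2k\Lambda}\bigr).
\]
\end{lemma}

The second supplies a family with many covers of size $k$.

\begin{lemma}\label{lem:lower}
There are pairwise disjoint sets $C_1,\dots,C_k$ with
\[
|C_1|\cdots|C_k|\ge k^k\exp\bigl(-(1+o(1))\sqrt{2k\Lambda}\bigr)
\]
and a $k$-uniform intersecting family $\mathcal G$ with $\tau(\mathcal G)=k$, each of whose edges contains some $C_j$.
\end{lemma}

The main theorem follows quickly.

\begin{theorem}\label{thm:main}
As $k\to\infty$,
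\[
r(k)=k^k\exp\Bigl(-(1+o(1))\sqrt{2k\log_2\log_2k}\Bigr).
\]
\end{theorem}

\begin{proof}
Lemma \ref{lem:upper} is one inequality. For the other, take $\mathcal G$ from Lemma \ref{lem:lower}, fix $x_1\in C_1$, and add all the sets $\{x_1,x_2,\dots,x_k\}$ with $x_j\in C_j$. They meet one another in $x_1$, and they meet every edge of $\mathcal G$. The enlarged family is intersecting, still has covering number $k$, and has at least $|C_1|\cdots|C_k|/k$ edges.
\end{proof}

Section \ref{sec:pre} collects notation and two general tools. Lemma \ref{lem:upper} is proved in Section \ref{sec:upper}. Lemma \ref{lem:lower} is deduced in Section \ref{sec:lower} from an auxiliary construction, which occupies Section \ref{sec:moves}. Both halves lead to the same optimization. For some parameter $p$, the $j$th edge used to locate a cover has about $p+\Lambda j/p$ useless vertices, and the average of this over $j\le k$ is smallest when $p=\sqrt{k\Lambda/2}$.

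\section{Preliminaries}\label{sec:pre}

We assume that $k$ is large. We write $[n]=\{1,\dots,n\}$ and $x^+=\max\{x,0\}$, and $H$ denotes Shannon entropy. The number of edges of $\ff$ containing a set $Y$ is $d(Y)$. Other letters are local to the section in which they appear.

We use the Guesser--Chooser language of \cite{AR}, in which Guesser identifies a hidden edge by asking for its first vertex in a test edge. If $\ff$ is intersecting and $\tau(\ff)=k$, then there is always a test edge that avoids the vertices found so far. Hence $d(Y)\le k^{k-|Y|}$.

A random set \emph{of density $\delta$} contains each element independently with probability $\delta$. A random set $M$ is \emph{$R$-spread} if $\Pr[Z\subseteq M]\le R^{-|Z|}$ for all $Z$. We need the spread lemma of Alweiss, Lovett, Wu, and Zhang \cite{ALWZ}, in the form given by Rao \cite{Ra} and Tao \cite{Ta}; see also \cite{BCW}.

\begin{lemma}\label{lem:spread}
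There is a constant $B$ with the following property. Let $M$ be an $R$-spread random subset of a finite set, with $|M|\le k$. If $0<\delta,\eta\le1/2$ and $R\ge B\delta^{-1}\log(k/\eta)$, then a random set of density $\delta$ contains some possible value of $M$ with probability at least $1-\eta$.
\end{lemma}

We always apply it with $\eta=1/k$ and $\delta R\ge\frac12\log^2k$. The next lemma is the spread approximation of Kupavskii and Zakharov \cite{KZ}, together with an entropy estimate.

\begin{lemma}\label{lem:pieces}
Let $A$ be a random subset of a finite set that always contains $S_0$, and let $R>1$. The values of $A$ can be split into pieces, each having a set $S\supseteq S_0$ contained in all of its members, so that $A\setminus S$ is $R$-spread conditionally on each piece. Moreover, the piece $\Pi$ containing $A$ satisfies $H(\Pi)\le2+\E|S\setminus S_0|\log R$.
\end{lemma}

\begin{proof}
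Suppose that the values not yet assigned have probability $r_i>0$. Take a maximal $S_i\supseteq S_0$ such that the unassigned values containing $S_i$ have probability $m_i\ge r_iR^{-|S_i\setminus S_0|}$. Let these values form the next piece. Maximality gives the spread property. The entropy bound follows from $\sum m_i\log(1/r_i)\le\int_0^1\log(1/x)\,dx<2$.
\end{proof}

\section{Proof of Lemma \ref{lem:upper}}\label{sec:upper}

We may assume that $|\ff|\ge k^k\exp(-2\sqrt{k\Lambda})$. Let
\[
w:=\Lambda\sqrt k,\qquad\kappa:=k-w,
\]
and choose $Y$ to maximize $d(Y)\kappa^{|Y|}$. Then $|\ff|\le d(Y)\kappa^{|Y|}\le k^k(\kappa/k)^{|Y|}$, so $t:=k-|Y|\ge k-2k/\sqrt\Lambda$. Let $F$ be obtained by deleting $Y$ from a uniformly random edge containing $Y$. By the choice of $Y$, the set $F$ is $\kappa$-spread. It covers $\mathcal A:=\{E\in\ff:E\cap Y=\emptyset\}$, and $\tau(\mathcal A)\ge t$. Since $1\le|F\cap E|$ and $\E|F\cap E|\le k/\kappa$,
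\begin{equation}\label{eq:once}
\Pr[\,|F\cap E|\ge2\,]\le w/\kappa\qquad\text{for all }E\in\mathcal A.
\end{equation}

We first group the edges into clusters, following Frankl \cite{Fr} and Zakharov \cite{Za}. The \emph{core} $C_j$ of cluster $j$ is the intersection of its edges.

\begin{claim}\label{cl:clusters}
The family $\mathcal A$ splits into at most $2k$ clusters, each with $|C_j|\ge k-3w$. At most $12wk$ pairs $(j,x)$ have $x$ in both $C_j$ and some other core.
\end{claim}

\begin{proof}
If $E,E'\in\mathcal A$ share $a$ vertices, then $1\le a/\kappa+(k-a)^2/\kappa^2$, because $F$ meets both. This gives $a(k-a)\le k^2-\kappa^2\le2kw$, so $a\le4w$ or $a\ge k-4w$. The second alternative is therefore an equivalence relation, and its classes are our clusters.

Fix an edge $E$ of cluster $j$ and put $a=k-|C_j|$. For each $x\in E\setminus C_j$ fix an edge $E_x\not\ni x$ of the same cluster. If $F\cap E=\{x\}$, then $F$ meets $E_x\setminus E$. With \eqref{eq:once} we get $1\le(k-a)/\kappa+w/\kappa+4wa/\kappa^2$, whence $a\le3w$.

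Next we show, by induction on $m$, that edges $E_1,\dots,E_m$ from distinct clusters satisfy
\begin{equation}\label{eq:surplus}
mk-|E_1\cup\dots\cup E_m|\le3wm .
\end{equation}
For any $m'\le m$ of these edges, the induction hypothesis and the bound $4w$ on pairwise intersections show that the corresponding left side is at most $7wm'$. So one of the $m'$ edges shares at most $14w$ vertices with the others. We may therefore order the edges so that each shares at most $14w$ vertices with its predecessors.

Fix an order of the vertices. Guesser goes through $E_1,\dots,E_m$, skips $E_i$ if it contains a vertex already found, and otherwise asks for the first vertex of $F\cap E_i$. Let $b_i$ count the vertices of $E_i$ that are known at that moment to lie outside $F$. Each value $Z$ of the set found has probability at most $\kappa^{-|Z|}$. So the chain rule gives
\[
\E\sum_{i\text{ asked}}\log\kappa\le H(\text{answers})\le\E\sum_{i\text{ asked}}\log(k-b_i).
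\]
Using $\ln y\le y-1$, we obtain $\E\sum_{i\text{ asked}}b_i\le wm$. Now let $x\in E_h\cap E_i$ with $h<i$. With probability $1-o(1)$ we have $|F\cap E_h|=1$, and $F$ avoids the vertices that $E_h$ and $E_i$ share with their predecessors. In that case both edges are asked, and $x$ is counted in $b_i$ for half of all vertex orders. Averaging over the orders proves \eqref{eq:surplus}.

Finally, take one edge from each of the $m$ clusters. By \eqref{eq:surplus}, at most $6wm$ of their incidences involve shared vertices. As $F$ meets all of these edges, $m\le t+6wm/\kappa$. Hence $m\le2k$.
\end{proof}

Let $X_0$ be the set of vertices lying in more than $\Lambda^2$ cores. Then $|X_0|\le12k^{3/2}/\Lambda$. Discard each cluster whose core has more than $\Lambda w$ vertices in other cores; there are at most $12k/\Lambda$ of these. From now on, edges are taken from the remaining clusters.

Put $C'_j:=C_j\setminus X_0$, and regard the index $j$ as a new element, the \emph{tag} of the cluster. The \emph{tail} of an edge $E$ of cluster $j$ is $(E\setminus C'_j)\cup\{j\}$; it determines $E$. We say that $E$ \emph{lists} $i$ if it meets $C'_i$, and that $E$ \emph{avoids} $T$ if $E\cup\{j\}$ is disjoint from $T$. With $s:=\Lambda^5\sqrt k$, the following hold.
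\begin{itemize}
\item Every tail has at most $s$ elements, and every edge lists at most $s$ tags.
\item If two edges have disjoint tails, then one lists the tag of the other.
\item Every set of fewer than $t-12k/\Lambda$ vertices and tags is avoided by some edge. To see this, replace each of its tags, and each discarded cluster, by a vertex of the corresponding core.
\end{itemize}

An \emph{$R$-kernel} is a set $P$, containing a tag, together with a family of edges whose tails contain $P$ and which supports a distribution making (tail)$\,\setminus P$ an $R$-spread set. The sets (tail)$\,\setminus P$ are its \emph{petals}. It avoids $T$ if all of its edges do. A $(\log^4k)$-kernel is simply called a kernel. A single edge with its whole tail is a kernel, so we may define
\[
p:=\max_{|T|\le k/\Lambda}\ \min\{|P|:P\text{ is a kernel avoiding }T\},
\]
and $1\le p\le s$. Let $T^*$ attain the maximum.

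Call a kernel \emph{$(j,W)$-good} if, with probability at least $1/2$ over a random set $W_*$ of density $1/4$, one of its edges does not list $j$ and has petal disjoint from $W\cup W_*$.

\begin{claim}\label{cl:population}
For every $T$ with $|T|\le k/(2\Lambda)$ there is a distribution $\pi_T$ on kernels of size at most $p$ avoiding $T$ with the following property. If $S$ is an $R$-kernel with tag $j$, where $R\le k^{1/4}$, and $W\supseteq S$, then
\[
\Pr_{P\sim\pi_T}[\,P\cap S=\emptyset\text{ and $P$ is $(j,W)$-good}\,]\le(\log^5k)/R .
\]
\end{claim}

\begin{proof}
Let $n_0$ be a power of two between $k^{0.8}$ and $2k^{0.8}$. For each dyadic interval $B\subseteq[n_0]$ with $|B|\ge\sqrt k$, take an independent random set $W_B$ of density $\sqrt k/(|B|\log^2k)$. Choose kernels $P_1,\dots,P_{n_0}$ of size at most $p$ in turn. The kernel $P_b$ is to avoid $T$, the earlier tags, and $W_B\cap P_a$ whenever $a<b$ both lie in $B$. We examine $W_B$ only on these sets $P_a$.

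For each length of $B$, the number of elements to be avoided is dominated by a binomial variable of mean at most $k\Lambda^5/\log^2k$. So, except with probability $1/k$, the forbidden set has size at most $k/\Lambda$ at every step. At a step where it is larger, which we call exceptional, we avoid only $T$. Let $\pi_T$ be the law of $P_b$ for a uniformly random $b$.

We may assume that $R\ge\log^5k$. Choose a length $n$ whose density lies between $\log^2k/R$ and $2\log^2k/R$, and let $B$ be the interval of length $n$ containing $b$. Suppose that step $b$ is not exceptional and that the event in the claim occurs. The edges of $P_b$ avoid the part of $W_B$ found so far, and the unexamined part is fresh. So, with conditional probability at least $1/2$, some edge $E'$ of $P_b$ does not list $j$ and has petal disjoint from $W\cup W_B$.

By Lemma \ref{lem:spread}, except with probability $1/k$ some edge $E$ of $S$ has its petal inside $W_B$. Choose $E$ as a function of $W_B$. If both $E$ and $E'$ exist, then either $E$ lists the tag of $P_b$ or the petal of $E$ meets $P_b$. By construction, each of these happens for at most $s$ non-exceptional indices in $B$. The probability in question is thus at most $2(2s/n+1/k)+1/k\le\log^5k/R$.
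\end{proof}

The next claim is the heart of the upper bound. We forbid $u$ random kernels and reveal an edge that avoids them. Each batch of $u$ revealed vertices can at most roughly double the entropy spent so far.

\begin{claim}\label{cl:long}
If $t-|T_0|\ge k/(2\sqrt\Lambda)$, then some edge avoiding $T_0$ has a tail of size at least
\[
p+(1-o(1))\Lambda(t-|T_0|)/p .
\]
\end{claim}

\begin{proof}
Let $u:=\lfloor(t-|T_0|-15k/\Lambda)/p\rfloor$, so that $u\ge\sqrt k/\Lambda^6$. Take a random set $W^\circ$ of density $\eta:=1/(4\Lambda)$. Draw $J=(P_1,\dots,P_u)$ in order, with $P_a\sim\pi_T$ for $T=W^\circ\cap(P_1\cup\dots\cup P_{a-1})$. If this $T$ is too large, which has probability $o(1)$, use $\pi_\emptyset$ instead. Let $\nu$ be the law of $(J,W^\circ)$.

Next take an independent random set $W_0$ of density $1/\log^2k$, and let $n_1:=\lceil\sqrt k\log k\rceil$. Choose $n_1$ edges in turn, each avoiding $T_0\cup T^*\cup\bigcup_aP_a$, the earlier tags, and the elements of $W_0$ in earlier tails. With probability $1-o(1)$ the last two sets never have more than $k/\Lambda$ elements together; if they do, we ignore them. Let $A$ be the tail of a uniformly random one of these edges, let $j$ be its tag, and put $W:=W^\circ\cup A$.

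Given $J$, the set $A$ is independent of $W^\circ$ and consists of elements at which $W^\circ$ has not been examined. So, given $J$ and $A$, the set $W$ is distributed as $W^\circ$ conditioned to contain $A$. Hence
\begin{equation}\label{eq:planted}
\text{the law of $(J,W)$ is at most $\eta^{-s}\nu$ pointwise.}
\end{equation}

Call $P_a$ \emph{fine} if it is $(j,W)$-good and shares no element of $W$ with an earlier kernel. We check that each $P_a$ is fine with probability $1-o(1)$. We may ignore the exceptional cases above, and then the second condition holds because $A$ is disjoint from the kernels. For the first, note that the edges of $P_a$ avoid the part of $W^\circ$ found before it was drawn. By Lemma \ref{lem:spread}, with probability $1-o(1)$ one of them, $E'$, has its petal in $W_0\setminus(W^\circ\cup W_*)$. At most $2s=o(n_1)$ of the $n_1$ tails meet this petal or have a tag listed by $E'$. Markov's inequality now shows that $P_a$ is $(j,W)$-good with probability $1-o(1)$.

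Let $\theta_0:=\lceil4\Lambda\rceil$ and $\theta_1:=\lfloor\frac14\log k\rfloor$. Condition on $j$, and apply Lemma \ref{lem:pieces} with $R=2^\theta$ for $\theta=\theta_0,\dots,\theta_1$, each time inside the previous pieces. This gives nested pieces $\Pi_\theta$ and sets $S_{\theta_0}\subseteq\dots\subseteq S_{\theta_1}\subseteq A$, where $S_\theta$ is a $2^\theta$-kernel avoiding $T^*$. Put $n(\theta):=\E|S_\theta|$, and $n(\theta):=0$ for $\theta<\theta_0$. Then $n(\theta_0)\ge p$. Define the convex nondecreasing function
\[
\Phi(y):=\sum_{0\le\theta<\theta_1}(y-n(\theta))^+ .
\]
Since $\Phi(n(\theta))=\sum_{\theta'\le\theta}\theta'(n(\theta')-n(\theta'-1))$, Lemma \ref{lem:pieces} gives
\begin{equation}\label{eq:entropy}
H(\Pi_\theta)\le\Phi(n(\theta))+O(\log k).
\end{equation}

Fix $\theta$ between $\theta_0$ and $\theta_1$. Draw $J'=(P'_1,\dots,P'_u)$ from the conditional law of $J$ given $(W,\Pi_\theta)$, conditionally independently of $A$. Let $D_a$ be the logarithm of the ratio between the probability of $P'_a$ given $(P'_1,\dots,P'_{a-1},W,\Pi_\theta)$ and its $\nu$-probability given $(P'_1,\dots,P'_{a-1},W)$. The negative part of a log-likelihood ratio has mean at most $1$. So the chain rule for relative entropy and \eqref{eq:planted} give
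\begin{equation}\label{eq:information}
\sum_a\E D_a^+\le H(\Pi_\theta)+s\log(1/\eta)+u .
\end{equation}

Let $\theta\le\theta'\le\theta_1$. Condition on $A$, $W$, and $P'_1,\dots,P'_{a-1}$, and apply Claim \ref{cl:population} to $S_{\theta'}\subseteq W$. The probability that $P'_a$ is fine and disjoint from $S_{\theta'}$, while $D_a\le\theta'-6\Lambda$, is at most
\[
2^{\theta'-6\Lambda}\cdot2^{-\theta'}\log^5k=1/\log k .
\]
The triple $(J',W,\Pi_\theta)$ has the same law as $(J,W,\Pi_\theta)$. So every $P'_a$ is disjoint from $S_\theta$, and is fine with probability $1-o(1)$. Also, no element of $W$ lies in two fine kernels. Hence there is a number $v=(1-o(1))u$, independent of $\theta$ and $\theta'$, such that
\[
(n(\theta')-n(\theta))^+\ge v-\sum_a\Pr[D_a+6\Lambda>\theta'] .
\]
The case $\theta'=\theta$ shows that this also holds for $0\le\theta'<\theta$. Summing over $\theta'$, we get
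\[
\Phi(n(\theta)+v)-\Phi(n(\theta))=\sum_{0\le\theta'<\theta_1}\bigl(v-(n(\theta')-n(\theta))^+\bigr)^+\le\sum_a\E D_a^++7\Lambda u .
\]
By \eqref{eq:entropy} and \eqref{eq:information}, with $Z:=u\Lambda^{13}$,
\begin{equation}\label{eq:double}
\Phi(y+v)\le2\Phi(y)+Z
\end{equation}
whenever $y=n(\theta)$. Between consecutive such values, $\Phi(y)$ is linear and $\Phi(y+v)$ is convex. So \eqref{eq:double} holds for all $y$ from $n(\theta_0)$ to $n(\theta_1)$.

We have $\Phi(n(\theta_0))\le\theta_0s\le Z$. Let $i$ be the least integer with $n(\theta_0)+iv>n(\theta_1)$. Iterating \eqref{eq:double} gives $\Phi(n(\theta_1))+Z\le2^{i+1}Z$, and then
\[
\theta_1v\le\Phi(n(\theta_1)+v)\le2^{i+2}Z .
\]
Thus $i\ge\Lambda-O(\log\Lambda)$, and $\E|A|\ge n(\theta_1)\ge p+(i-1)v$, as required.
\end{proof}

It remains to count the values of $F$. If $F$ misses $C_j$, then, in the notation of the proof of Claim \ref{cl:clusters}, it contains some $x\in E\setminus C_j$ and a vertex of $E_x\setminus C_j$. This has probability at most $(3w/\kappa)^2$. So at least half of the values of $F$ miss at most $40\Lambda^2$ cores.

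For such an $F$, tell Guesser which cores are missed and tell him the set $Z=F\cap X_0$. Suppose that he knows $x\le t-k/\sqrt\Lambda$ vertices of $F$. He applies Claim \ref{cl:long} to these vertices and the missed tags. If the resulting edge has tag $j$, then $F$ has a new vertex in $C'_j$. So there are at most $k-f(x)$ possible answers, where
\[
f(x)=p-1+(1-o(1))\Lambda(t-x)/p\le s .
\]
For larger $x$ he uses any edge of $\mathcal A$ disjoint from the known vertices, and we set $f(x)=0$. Therefore
\[
d(Y)\le2(2k+1)^{40\Lambda^2}\,k^t\exp\Bigl(-\frac1k\sum_{x<t}f(x)\Bigr)\sum_{Z\subseteq X_0}\Bigl(\frac{e^{s/k}}k\Bigr)^{|Z|}.
\]
The last sum is at most $\exp(2|X_0|/k)=\exp(o(\sqrt k))$, while
\[
\frac1k\sum_{x<t}f(x)\ge(1-o(1))\Bigl(p+\frac{k\Lambda}{2p}\Bigr)\ge(1-o(1))\sqrt{2k\Lambda}.
\]
Since $|\ff|\le k^{|Y|}d(Y)$, Lemma \ref{lem:upper} follows.

\section{Proof of Lemma \ref{lem:lower}}\label{sec:lower}

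Fix $0<\eps<1/10$; implied constants may depend on it. Let
\[
P:=\sqrt{k\Lambda/2}.
\]
As in \cite{FWYZ}, an edge will consist of a large core, some auxiliary vertices, and a vertex in each core that the auxiliary vertices fail to take care of. The auxiliary vertices come from the following lemma.

\begin{lemma}\label{lem:moves}
There are a set $V$ of at least $k^{1.001}$ players and a set $X$ of $k^{O(1)}$ vertices with the following property. Each player $v$ has a pool $X_v\subseteq X$ of size at most $k^{0.55}$ and a family of moves $(A,N)$, where $A\subseteq X$ and $N\subseteq V$, such that:
\begin{enumerate}
\item if $(A,N)$ and $(A',N')$ are moves of distinct players $v$ and $v'$, then $A\cap A'\ne\emptyset$, or $v'\in N$, or $v\in N'$;
\item for every $T\subseteq X$ with $|T|\le k$, at least $\eps|V|/2$ players $v$ have a move with $A\cap T=\emptyset$ and
\[
|A|\le(1+3\eps)(P+\Lambda|T|/P),\qquad|A\setminus X_v|+|N|\le\Lambda^{0.4}\sqrt k .
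\]
\end{enumerate}
\end{lemma}

Call a move as in (2) \emph{cheap for $T$}. Give each of $k$ clusters its own $\lceil\log^2k\rceil$ players, at random. For a given $T$, the probability that $y$ given clusters all lack a cheap move is at most $(1-\eps/2)^{y\log^2k}$. Take $y=\lfloor\eps|T|/2\rfloor+1$ and apply the union bound. We may then fix an assignment in which, for all $T$ with $|T|\le k$,
\begin{equation}\label{eq:cheap}
\text{at most $\eps|T|/2$ clusters have no move that is cheap for $T$.}
\end{equation}

Cluster $j$ gets a core $C_j$ and a set $Z_j$ of private vertices; all of these sets are new and pairwise disjoint. A set \emph{touches} the cluster if it meets $C_j\cup Z_j$. We also take disjoint new sets $\Omega_a$, for $a\in\mathbb Z/3\mathbb Z$, each made of $L$ pairs. We omit rounding in the parameters
\[
\ell_0=\Lambda^{0.4}\sqrt k+3,\qquad\ell=k^{0.6},\qquad B=k^{0.62},\qquad L=k^{0.63}.
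\]
The whole ground set will have size $k^{O(1)}$. The last $3k^{0.61}$ clusters are \emph{reserves}, with $k^{0.61}$ of each type $a\in\mathbb Z/3\mathbb Z$, and the others are \emph{ordinary}. The reserves are there to defeat covers that contain a whole core. We now describe the possible \emph{shapes} of the edges. All codes below exist by the greedy argument.

An ordinary cluster has $|C_j|=k-s_j$, where $s_j:=\lceil(1+6\eps)(P+\Lambda j/P)\rceil$. Its private vertices are $s_j$ padding vertices and $O(\ell_0)$ groups of $k^{0.05}$ vertices. To each set $\rho$ of at most $\ell_0$ vertices assign a \emph{signature}, consisting of one vertex from each group, so that the signatures of distinct sets differ in at least $\ell_0$ groups. Let $W_j$ be the union of $Z_j$ and the pools of the cluster's players; then $|W_j|\le k^{0.57}$. A shape is a $k$-set consisting of $C_j$, a set $\rho$ of at most $\ell_0$ vertices outside $C_j\cup W_j$, the signature of $\rho$, and some pool and padding vertices.

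A reserve of type $a$ has $|C_j|=k-2L-\ell$ and $\ell$ private padding vertices. It also has $2L$ disjoint \emph{slots}, each formed by a pair of $\Omega_a$ or $\Omega_{a-1}$ and one further private vertex. To each $\ell$-set $\rho$ assign a binary codeword of length $L$, with distinct codewords at distance more than $3B$. We read a codeword as a choice of one vertex from each pair of $\Omega_a$. A shape consists of $C_j$, an $\ell$-set $\rho$ outside $C_j$ and the slots, and one vertex from each slot. The choices in the $\Omega_a$-slots must follow the codeword of $\rho$ in all but $B$ places. The following is immediate.
\begin{itemize}
\item[$(*)$] Suppose that $T$ does not touch this reserve and that $|T\cap\Omega_a|<B$. Then every set of at most $\ell$ vertices outside $T$, of which at most one lies in the slots, extends to a shape disjoint from $T$. The remaining choices in the $\Omega_{a-1}$-slots may be any vertices outside $T$.
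\end{itemize}

A shape of cluster $j$ is an edge of $\mathcal G$ if, for some move $(A,N)$ of one of its players, it contains $A$ and meets every shape of every cluster that owns a player in $N$. One way to meet all shapes of a cluster is to contain a vertex of its core. By Lemma \ref{lem:moves}(1), the family $\mathcal G$ is intersecting.

\begin{claim}
Every set $T$ with $|T|<k$ is disjoint from some edge of $\mathcal G$.
\end{claim}

\begin{proof}
Here ``cheap'' means cheap for $T\cap X$. First suppose that $T$ contains no core. Let $x$ count its vertices outside $\bigcup_j(C_j\cup Z_j)$. At least $x+1$ clusters are untouched. Remove those without a cheap move and the ordinary ones with $j<(1-\eps)x$. If $x\ge B$, remove the reserves as well. By \eqref{eq:cheap} we have removed at most $x$ clusters. In a remaining one, take a cheap move $(A,N)$, and add to $A$ a vertex outside $T$ from each core required by $N$. The result extends to a shape disjoint from $T$, by the choice of $s_j$ or by $(*)$.

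Now suppose that $C_j\subseteq T$. Then $|T\setminus C_j|<3L$, so $T$ contains no other core. In each of the three cases below we use an untouched cluster with a cheap move, which exists by \eqref{eq:cheap}. We proceed as before, except that the shapes of cluster $j$ must be met in a different way.

Let $j$ be ordinary, so that $|T\setminus C_j|<s_j$. If a shape $E$ of $j$ misses $W_j\setminus T$, then $E\setminus\rho\subseteq T$, and so $|T\setminus E|<\ell_0$. Hence $T$ contains no signature other than that of $E$, and all such shapes have the same $\rho$. Some $y\in\rho$ lies outside $T$, because $|T|<k$. Thus $W_j\setminus T$, together with at most one more vertex $y\notin T$, meets every shape of $j$. A reserve can include this set by $(*)$.

Let $j$ be a reserve with a slot disjoint from $T$. That slot meets every shape of $j$, and an ordinary cluster with index at least $k/2$ can include it.

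Finally, let $j$ be a reserve of type $a$, all of whose slots meet $T$. Then $T$ has fewer than $\ell$ vertices outside $C_j$ and these slots, and it contains fewer than $\ell$ of their pairs. We use a reserve of type $a+1$. From each pair of $\Omega_a$ not contained in $T$, it chooses a vertex outside $T$. Consider a shape of $j$ that contains at most one chosen vertex. Its codeword picks the partner of a chosen vertex in all but $B+\ell+1$ places. By the distance of the code, all such shapes have the same $\rho$, and there is some $y\in\rho\setminus T$. We include $y$ as well, which alters at most one of our choices, and apply $(*)$.
\end{proof}

So $\tau(\mathcal G)=k$. Each $k-|C_j|$ is $o(k)$, and
\[
\frac1k\sum_j(k-|C_j|)\le(1+7\eps)\Bigl(P+\frac{k\Lambda}{2P}\Bigr)=(1+7\eps)\sqrt{2k\Lambda}.
\]
As $\eps$ was arbitrary, Lemma \ref{lem:lower} follows.

\section{Proof of Lemma \ref{lem:moves}}\label{sec:moves}

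At the price of $P$ vertices, a player will confine the opponents that it may fail to meet to about $|T|/P$ small sets. It then shrinks each of these sets to a single opponent. One extra vertex nearly squares the factor by which a set has been shrunk, so about $\Lambda$ vertices per set suffice. Everything else serves to repair rare failures at negligible cost.

\subsection*{Plans}
Sets of players are ordered, with products ordered lexicographically. Their sizes, and all widths, scales, and interval lengths, are powers of two. An \emph{$\ell$-interval} is a dyadic interval of length $\ell$. We write $\rd y$ for the largest power of $16$ not exceeding $y$.

A \emph{plan} between a set $U$ of left players and a set $V$ of right players consists of a vertex set and a rule. A player is given a forbidden set $T$ of vertices, and \emph{requests} a set of opponents. The rule tells it to \emph{take} a set $A$ of vertices outside $T$, to \emph{list} a set $N$ of opponents, and to \emph{abandon} a set of opponents, the last depending only on the player and $T$. Two opponents are \emph{connected} if they take a common vertex or one lists the other. They must be connected whenever one requests the other and neither abandons the other, \emph{even if they were given different forbidden sets}. In a \emph{full} plan everybody requests all opponents.

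Relative to a \emph{width} $K$, a player's \emph{unit} is its number of opponents divided by $K$, and
\[
z:=|T|K^2/(|U||V|).
\]
We measure $|A|$ and $|N|$ in units unless we say otherwise. A mean is taken over the players of one side, and a bound on a mean applies to both sides and to all $T$. A plan has \emph{rate} $\beta$ if the mean fraction of opponents abandoned is at most $\beta z$.

We often partition $U\times V$ into rectangles of equal dimensions and put a plan on each, using disjoint vertex sets. The $z$ of the union is then the average of the $z$ of the parts, and units add up. So the bounds below pass from the parts to the union.

A \emph{box} of scale $s$ and cost $L$ is a full plan in which the mean of $(|A|-Ls)^++|N|$ is at most $L|T|/s$. In this definition $|A|$ and $|N|$ are actual sizes.

\begin{claim}\label{cl:tree}
Between any $I$ and $J$ there is a box of scale $1$ and cost $O(\log(2|I||J|))$ in which nobody is abandoned.
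\end{claim}

\begin{proof}
The vertices are the pairs $(I',J')$ of dyadic intervals in $I$ and $J$. A left player $u$ calls $J'$ blocked if some $(I',J')\in T$ has $u\in I'$. For each maximal unblocked $J'$ it takes all $(I',J')$ with $u\in I'$. It lists the opponents lying in no unblocked interval. A right player $v$, for each $J'\ni v$, takes $(I',J')$ for all maximal $I'$ with $(I',J')\notin T$, and lists the opponents lying in no such $I'$.

If $u$ does not list $v$, then $v$ lies in a maximal unblocked $J'$. Then $v$ either lists $u$ or takes some $(I',J')$ with $u\in I'$, which $u$ also takes. Each maximal interval is the whole set or a child of an interval ruled out by an element of $T$. So $u$ takes at most $(1+\log|I|)(1+2|T|)$ vertices, and $v$ takes at most $1+\log|J|+2|T|$. Both lists have size at most $|T|$.
\end{proof}

\subsection*{Rescues}
A \emph{rescue} with $S$ \emph{seeds} and \emph{grain} $\ell$ consists of permutations $\pi_1,\dots,\pi_S$ of $V$ and a plan between $[S]\times U$ and $V$ in which only left players make requests. The request $Q$ of $(\xi,u)$ must be such that $\pi_\xi(Q)$ is a union of $\ell$-intervals. We write $\rho$ for the mean of $|Q|/|V|$. Left players may use one another's requests, since in every application these are determined by the overall forbidden set. Some left players, determined by the requests alone, \emph{withdraw}: their requests are cancelled.

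Rescues are built in rounds. The permutations come from a standard random expander.

\begin{claim}\label{cl:round}
Let $D$ be a large power of $16$, and let $b\le\ell\le|V|$ be powers of two with $\log b\le\sqrt D$. Suppose that there is a box of scale $s$ and cost $L$ between sets of sizes
\[
|I|=sK/D^{3/4}\le|U|,\qquad|J|=\min\{sK/D^{5/4},\,\ell/b\}.
\]
Then there is a rescue with $D$ seeds and grain $\ell$, except that each left player leaves aside a residual union of $(\ell/b)$-intervals. At most a fraction $D^2\rho$ withdraw, the residual sets have mean density at most $D\rho/b$, and the mean of $(|A|-LD^{-1/4})^++|N|$ is at most
\[
LD^{-1/4}z+\rho L(D^{5/4}+sbK/\ell).
\]
Opponents are abandoned only inside copies of the box.
\end{claim}

\begin{proof}
Call the $(\ell/b)$-intervals atoms, and let $\pi_1,\dots,\pi_D$ permute the atoms independently at random. Put $g=|V|/\ell$. Given a union $H$ of $f$ of the $\ell$-intervals, call an atom \emph{heavy} if at least $\sqrt D$ of the permutations map it into $H$. For $1\le f\le g/D$, the probability that some $H$ has $f$ or more heavy atoms is at most
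\[
\binom gf\binom{gb}f\left(\binom D{\sqrt D}\Bigl(\frac fg\Bigr)^{\sqrt D}\right)^f\le\Bigl(e^2bD^2\bigl(e/\sqrt D\bigr)^{\sqrt D}\Bigr)^f\le4^{-f}.
\]
Fix permutations for which this never happens.

For $u\in U$ let $H_u=\bigcup_\xi\pi_\xi(Q_{\xi,u})$; its mean density is at most $D\rho$. If its density exceeds $1/D$, then all the players $(\xi,u)$ withdraw. Otherwise their residual set is the union of the heavy atoms of $H_u$. This gives the first two bounds.

Partition $U\times V$ in any way into rectangles $I\times J$ with each $J$ an interval, and put a box on each. Right players play in all of their boxes, and listing $u$ means listing all the $(\xi,u)$. The player $(\xi,u)$ acts as $u$ in those boxes whose $J$ it has requested and not left aside. For each $u$ and $J$, at most $\sqrt D$ seeds do so.

In actual sizes, a right player pays the fixed amount $Ls|U|/|I|$, and on average at most $DL|T||J|/(s|V|)$ more. A left player pays on average at most $\rho Ls|V|/|J|+L|T||I|/(s\sqrt D|U|)$. Now divide by the units $D|U|/K$ and $|V|/K$, and use $z=|T|K^2/(D|U||V|)$.
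\end{proof}

\begin{claim}\label{cl:rescue}
Fix $h$. Let $K\le|U|$ be large, let $\log^{12}K\le b\le K$, and let $\ell\le\min\{b^h,|V|\}$. There is a rescue with grain $\ell$ in which nobody is abandoned. Its number of seeds is $(\log K)^{O(1)}$ and does not depend on $U$ or $V$. At most a fraction $(\log K)^{O(1)}\rho$ withdraw. For some $\delta=O(1/\log^2K)$, the mean of $(|A|-\delta)^++|N|$ is at most
\[
\delta z+(\log K)^{O(1)}\rho\,(1+bK/\ell).
\]
\end{claim}

\begin{proof}
Apply Claim \ref{cl:round} at most $h$ times, with $D=\rd{\log^{12}K}$ and the boxes of Claim \ref{cl:tree}. The grains are $\ell,\ell/b,\dots$, and the last round uses a smaller $b$ if necessary, so as to end at grain $1$. A seed is a sequence $(\xi_0,\xi_1,\dots)$, and its permutation is $\pi_{\xi_0}\circ\pi_{\xi_1}\circ\cdots$, with factors from the respective rounds. Round $i$ has a separate copy for each value of the later seeds, in which $V$ is viewed through the later permutations. Its residual sets are the requests of round $i+1$, and the final residual sets are listed.

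The requests of round $i$ have grain $\ell/b^i$ and mean density at most $(D/b)^i\rho$. The final residual sets have mean size at most $D^h\rho K/\ell$ units. It remains to add up the bounds of Claim \ref{cl:round}.
\end{proof}

\subsection*{Squaring}
The following configuration is a robust relative of a Nikodym set: its blocks contain lines with a point removed.

\begin{claim}\label{cl:gadget}
For every $\eta>0$ there are $c\in(0,\eta)$ and $Z>2$ such that the following exist for all large $n$: a set $G$ with $Z^n/2<|G|\le Z^n$, an indexed family of $2^{O(n)}$ subsets of $G$ called blocks, and $Q\le|G|^2$ directions. Each direction partitions $G$ into $h$ lines of size at most $(1+2/n)|G|/h$. Here $|G|$, $Q$, and $h$ are powers of two, and $|G|^{1/2}\le h\le|G|^{1/2+\eta}$. For each of its lines, the direction uses a nonempty set of blocks, each of which misses at most one point of the line. Furthermore:
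\begin{enumerate}
\item each point lies in at most $2^{-2cn}Q$ blocks;
\item each direction uses at most $|G|^2$ blocks, and each block $B$ is used by at most $|G|/|B|$ directions;
\item any $x$ blocks spoil at most $n^3x$ directions, where a direction is spoiled if all the blocks used for one of its lines are among them.
\end{enumerate}
\end{claim}

\begin{proof}
We work in $\mathbb R^n$, with volume normalized so that the ball $B(y,r)$ has volume $r^n$. Let $\alpha$ be a small constant, $\beta=\alpha/10$, $R=200/\alpha$, and $Z=R/\alpha$. A maximal $\alpha$-separated subset of $B(0,R)$ has at least $Z^n$ points, and we take $G$ inside it. Let $h$ be the power of two with $(2R)^n\le h<2(2R)^n$. It satisfies the stated bounds when $\alpha$ is small.

Tile space by cubes of diameter $\beta^2$. Their volume $v$ satisfies $(\beta^2/5)^n\le v\le\beta^{2n}$. Each cube that meets $B(0,R+2)$ indexes a block, consisting of the points of $G$ within $2-4\beta^2$ of its centre. Choose $Q$ with
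\[
\tfrac18(2-2\beta^2)^n<Qv\le\tfrac14(2-2\beta^2)^n .
\]
Then $Q\le|G|^2$. A point lies in at most $(2-3\beta^2)^n/v$ blocks, which gives (1).

We generate the directions independently. For each, choose $\lceil n^2(R+1)^n\rceil$ centres $y$ uniformly in $B(0,R+1)$. For each centre, choose $\lceil n^2\beta^{-n}\rceil$ points $o$ uniformly in $B(y,1)$. With high probability, in every direction the balls $B(y,1)$ cover $G$. Assign each point to one ball containing it, and cut the resulting parts into lines of the permitted size. This needs at most $h$ lines, and we add empty ones to the first part to have exactly $h$. The lines belonging to $y$ use the blocks of the cubes containing its points $o$.

If $x\in G\cap B(y,1)$ is outside the block of $o$, then $|x-o|>2-5\beta^2$. The parallelogram law for $x-y$ and $y-o$ gives $|x-(2y-o)|^2<20\beta^2<(\alpha/2)^2$. So there is at most one such $x$.

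A given block is used by at most $n^4(2/\beta)^n$ directions in expectation. By Chernoff's inequality, with high probability no block is used by more than $(3/\beta)^n$. A block has at most $(5/\alpha)^n$ points, and $(15/\alpha\beta)^n\le|G|$. This gives the second part of (2), and the first part is clear.

For (3), fix $x$ cubes, where $1\le x\le Q$, and let $W$ be their union. Put
\[
Y:=\{y:\vol(B(y,1)\setminus W)\le\beta^n/4\}.
\]
If $y\in Y$ and $|y'-y|\le1-\beta^2$, then the half of $B(y',\beta)$ facing $y$ lies in $B(y,1)$. So $W$ fills at least a quarter of $B(y',\beta)$. By Fubini's theorem,
\[
\vol\bigl(Y+B(0,1-\beta^2)\bigr)\le4xv=:r^n,\qquad r\le2-2\beta^2 .
\]
The Brunn--Minkowski inequality states that $\vol(Y+Y')^{1/n}\ge\vol(Y)^{1/n}+\vol(Y')^{1/n}$ for nonempty compact sets. It yields $\vol Y\le(r/2)^n\le x/Q$. A centre outside $Y$ has all of its points $o$ in $W$ with probability at most $e^{-n^2/4}$. So a direction is spoiled with probability at most $3n^2x/Q$, and more than $n^3x$ directions are spoiled with probability at most $2^{-n^3x}$. A union bound over the $2^{O(nx)}$ choices of cubes finishes the proof, as the cases $x=0$ and $x>Q$ are trivial.
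\end{proof}

A \emph{reduction} from width $K$ to width $K'$, with $g$ \emph{classes} and scale $\sigma_0$, is a plan of the following kind. Both sides are copies of $[g]\times Y$, where $|Y|=K\sigma_0$, and there are maps $\lambda_\gamma:Y\to[K'\sigma_0]$ for $\gamma\in[g]$. A player of class $\gamma$ sees the opponent $(\gamma',y)$ under the \emph{label} $(\gamma',\lambda_\gamma(y))$. Players request whole labels and abandon whole classes. The \emph{imbalance} is the size of the largest fibre of the maps $\lambda_\gamma$, divided by $K/K'$.

For each left class and right class, the two sets of labels form a \emph{board}. If a plan of width $K'$ is put on every board, then each player can act there as its own label, and request the labels that it is told to list. Units and $z$ are consistent under this operation, and means grow by at most the imbalance.

\begin{claim}\label{cl:reduction}
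There is $c>0$ such that the following holds whenever $K_*$ is large and $K_*<K\le k$. There are $K'\in[\sqrt{K_*},K_*]$, $g\le k^{0.01}$, and $\delta=O(1/\log K_*)$ such that, at every scale, there is a reduction from $K$ to $K'$ with $g$ classes, imbalance at most $1+\delta$, and rate $K_*^{-c}$. Each player has a pool of at most $k^{0.01}$ units of vertices. It also has a number $e\ge0$, which depends only on the player and $T$ and has mean at most $\delta z$. If it requests $q$ units of labels, then
\[
|N|\le q+e,\qquad|A|\le\bigl((1+\eps)\log\log K+O(1)\bigr)(q+e)+\delta,
\]
and at most $O(q+e)+\delta$ units of $A$ lie outside its pool.
\end{claim}

\begin{proof}
We first construct a single step, depending on a constant integer $m$. Use Claim \ref{cl:gadget} with a small $\eta$, writing $c_0$ for its constant. Take the largest $n$ with $2^{c_0n}|G|^m\le K$. Then $\mu:=K/|G|^m$ is $\Theta(2^{c_0n})$. Put $K':=\mu h^m$, so that $K^{1/2}\le K'\le K^{1/2+2\eta}$. Let
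\[
Y=[\mu\sigma_0]\times G^m,
\]
and call the sets $\{f\}\times G^m$ cells. Take the rescue of Claim \ref{cl:rescue} with grain $|G|^m$ and $b=\rd{\sqrt\mu}$, and let $\pi_1,\dots,\pi_S$ be its permutations of $Y$. The classes are the pairs $(\xi,\omega)$ of a seed and a direction. There are $SQ\le K^{3/m}$ of them, and the unit is $\sigma=SQ\sigma_0$. If $\pi_\xi(y)=(f,x_1,\dots,x_m)$, then $\lambda_{\xi,\omega}(y)$ consists of $f$ and the lines of $\omega$ through $x_1,\dots,x_m$. The imbalance is $1+O(1/n)$.

We describe how left requests are served; right requests are served by a mirror copy. Consider $u=(\xi,\omega,y)$ and $v=(\xi',\omega',y')$. Let $f$ be the first coordinate of $\pi_{\xi'}(y)$, and let $\pi_\xi(y')=(f',x_1,\dots,x_m)$. The vertices are the tuples
\[
(\xi,f,\xi',\omega',f',i,B),\qquad i\in[m],\quad B\text{ a block}.
\]
The player $v$ takes all such vertices outside $T$ that have $x_i\in B$, for all $\xi$ and $f$. By Claim \ref{cl:gadget}(1), these amount to at most $m\mu2^{-2c_0n}$ units. For each such vertex that lies in $T$, it calls for a rescue of cell $f$ in every class $(\xi,\omega)$ whose direction uses $B$.

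The player $u$ calls for a rescue of the cell of $v$ if, for some $i$, the blocks of the corresponding forbidden vertices spoil $\omega$. It does so whatever its request is. Otherwise, for each requested label in that cell and each $i$, it takes one unforbidden vertex whose block is used for the $i$th line of the label. At most one opponent with this label has every coordinate outside the chosen block, and $u$ lists that opponent.

The calls are served by one rescue for each opposing class, and a player who withdraws abandons that class. Suppose that $u$ requests $v$, and neither lists it nor calls for its rescue. Then $u$ takes a vertex with $x_i\in B$, and $v$ either takes that vertex or calls for the rescue of $u$. So we have a plan.

The pairs of players are divided equally among $(\mu\sigma)^2$ pairs of cells. By Claim \ref{cl:gadget}(3), the calls of the left players fill at most $n^3|T|$ of these. By (2), the calls of the right players amount to at most $|T|$ of them. So $\rho\le2n^3z/\mu^2$ on average. Since $bK/\ell\le\mu^{3/2}$, Claim \ref{cl:rescue} shows that the step has rate $K^{-\Omega(1)}$, and that
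\[
|N|\le q+e,\qquad|A|\le mq+e+\delta,
\]
where $\delta=O(1/\log^2K)$ and $e$ has mean at most $\delta z$. If $m=1$, the vertices counted by $mq$ lie in a fixed set of at most $\mu|G|^2\le K^2$ units.

A step can be composed with a reduction from $K'$ that has $g'$ classes. Take $g'\times g'$ copies of the step. For each pair of its classes, unite the corresponding boards of all the copies, and put the second reduction on the union. The result is again a reduction. Numbers of classes and imbalances multiply. The coefficients of $q+e$ in $|A|$ add, and so, up to the imbalance, do the rates and the terms $e$ and $\delta$.

Compose steps until the width is at most $K_*$. Use $m=2000$ while the width exceeds $k^{1/2000}$, and $m=1$ afterwards. If $\eta$ is small, there are at most $(1+\eps)\log\log K$ steps, and $O(1)$ of them have $m>1$. The logarithms of the widths decrease by a factor of at least $3/2$ at each step. This gives the bounds on $g$, $\delta$, the imbalance, and the rate. The pool is the union of the fixed sets from the steps with $m=1$.
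\end{proof}

\begin{claim}\label{cl:full}
Let $K_*$, $K$, and $g$ be as in Claim \ref{cl:reduction}. For every $s\ge g$ there is a box of scale $s$ and cost $O(\log K_*+\log\log K)$ between two sets of $Ks$ players. It has rate $K_*^{-c}$ relative to the width $K$, and the abandoned sets are unions of $(Ks/g)$-intervals.
\end{claim}

\begin{proof}
Tile each board of the reduction with $K'\times K'$ boxes from Claim \ref{cl:tree}.
\end{proof}

From now on $K:=\rd{k^{0.51}}$. Claim \ref{cl:rescue} needs $\rho$ to be below a negative power of $\log k$. The new boxes let us handle much denser requests. The price is that, for each $T$, a few players are \emph{lost}: they make no move, and nothing is required of them.

\begin{claim}\label{cl:strong}
If $|U|=|V|\ge k^{0.9}$, there is a rescue with grain $\rd{k^{0.9}}$ in which nobody is abandoned. Its number of seeds $S$ satisfies $\Lambda^{10}\le S\le2^{O(\Lambda)}$ and does not depend on $U$ or $V$. At most a fraction $\Lambda^{40}\rho$ withdraw, at most a fraction $2^{-\Lambda^2/2}(1+z)$ of either side are lost, and the mean of $|A|+|N|$ is $O(1+z+\Lambda^{40}\rho)$.
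\end{claim}

\begin{proof}
Begin with a round of Claim \ref{cl:round} with $D=\rd{\Lambda^{20}}$, $b=\rd{2^{\Lambda^2}}$, and $s=\rd{k^{0.1}}$. Here $|J|=|I|/\sqrt D$. Claim \ref{cl:full} with $K_*=2^{\Lambda^3}$ gives an $|I|\times|I|$ box of cost $O(\Lambda^3)$. Let each member of $J$ own $\sqrt D$ consecutive right positions of this box. It plays one at which both $(|A|-Ls)^++|N|$ and the abandoned fraction are at most three times their averages over its positions. This is a box of the required dimensions.

We must still connect the players to the residual sets, and to the sets abandoned in the boxes. These are unions of $\rd{Kk^{0.08}}$-intervals, of mean density $2^{-\Lambda^2+O(\Lambda)}(1+z)$. We use Claim \ref{cl:rescue} with this grain and $b=\rd{k^{0.05}}$; say that it has $S'$ seeds. For the left players we append it to our round, just as rounds were appended in its proof. Thus $S=DS'$.

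For the right players, in each copy of our round split $V$ into $S'$ equal intervals, which serve as their seeds. For the interval with seed $\xi$, choose the sides $I$ of the boxes to be intervals of $U$ as viewed through $\pi_\xi$. The sets abandoned by right players are then admissible requests, and we add one rescue in the reverse direction for each of the $D$ copies of $U$. A player who withdraws from any of these auxiliary rescues is lost. Each player is in $2^{O(\Lambda)}$ of them, and the bounds follow.
\end{proof}

\subsection*{The construction}
Let $\sigma:=\rd{\sqrt k}$ and $p:=P/\sigma$. The set of players is $V=[S]\times Y$, where $|V|=K\sigma$, and where $S$ and the permutations $\pi_1,\dots,\pi_S$ of $Y$ come from Claim \ref{cl:strong}. The set $\{a\}\times Y$ is \emph{team} $a$. The overall unit is $\sigma$, and $z=|T|/\sigma^2=O(1)$.

Take the reduction of Claim \ref{cl:reduction} with $K_*=2^{\Lambda^3}$. It leads from $K$ to some width $K_0$, and has $g$ classes. Let the \emph{top box} be that of Claim \ref{cl:full} for the width $K_0$ and $K_*=2^{\Lambda^{0.1}}$. It has cost $O(\Lambda^{0.1})$, rate $2^{-c\Lambda^{0.1}}$, and some number $g_1$ of classes. Write
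\[
Y=[S]\times Y',\qquad Y'=[Sg_1]\times[g]\times Y_0,\qquad|Y_0|=K\sigma_0\ge k^{0.9}.
\]
A \emph{station} lies between two copies of $Y'$ and contains $Sg_1\times Sg_1$ copies of the reduction. For each pair in $[g]^2$, the corresponding boards unite into a \emph{table}, whose set of labels on each side is $\Gamma=[Sg_1]\times[K_0\sigma_0]$.

Each label comes to its table with a list of opposing labels, supplied by a top box. The lists of each side pass through a \emph{filter} of some weight $p'$, defined as follows. Split that side into groups of $\lfloor K_0/p'\rfloor$ labels, the last possibly smaller. For each group $I$, each $u\in I$, and each opposing label $v$, there are a \emph{gate} $(I,v)$ and a \emph{marker} $(u,v)$.
\begin{itemize}
\item For each $v$ on its list, $u$ takes the gate and the marker if neither is forbidden. Otherwise it requests $v$ in the reduction.
\item The label $v$ takes all unforbidden gates $(I,v)$. For each forbidden gate $(I,v)$ and each $u\in I$, it takes $(u,v)$ if this is unforbidden, and otherwise requests $u$.
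\end{itemize}
So if one label lists another, their players are connected, unless one abandons the other in the reduction. The gates taken by $v$ amount to at most $(1+o(1))p'$ units. The forbidden gates $(I,\cdot)$ of the group of $u$ have mean at most $z/p'$ units, and so do the markers taken by $v$. Requests caused by forbidden markers have mean at most $z/K_0$ units.

We now assemble three layers. Their vertex sets are disjoint, with one stated exception. Every rescue comes from Claim \ref{cl:strong}, with all of $V$ on the left and one team on the right.

\emph{First layer.} For teams $a\ne a'$, give $(a,y)$ the position $\pi_{a'}(y)$ and $(a',y')$ the position $\pi_a(y')$. For each pair $(\phi,\phi')$ of first coordinates of these positions, put a station between the corresponding players. Each of its tables has a top box and two filters of weight $p$. For a position $y$ with first coordinate $\phi$, let $\kappa(a,a',y,\phi')$ be the number of forbidden gates, in units of the station, that belong to the groups of the member of team $a$ in position $y$. A group represents at most $(1+o(1))K/p$ players. So the average of $\kappa$ over all its arguments is at most $(1+o(1))z/p$.

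Put $\Theta_i=\Lambda^{50i}$. Depending on $T$, choose $1\le i\le\log\Lambda$ so that the values of $\kappa$ in $(\Theta_{i-1},\Theta_i]$ contribute an $o(1)$ share of this average. A player with $\kappa>\Theta_i$ abandons the whole station and requests nothing in it. The total mean density abandoned in this layer is $O(1/\Theta_i)$. The player $(a,y)$, with seed $a$, requests what it has abandoned in team $a'$ in a rescue. If it withdraws, we say that it \emph{flags} $a'$. The mean fraction of teams flagged is $O(\Lambda^{-10}/\Theta_{i-1})$.

\emph{Second layer.} For each $a$, team $a$ is placed on the left and all of $V$ on the right. A right player $(a',y')$ again has the position $\pi_a(y')$. Towards the right players whose position has first coordinate $\phi'$, the left player $(a,y)$ has the position $\pi_{\phi'}(y)$. For each $(\phi,\phi')$ and each $a'\ne a$ there is a station. Right players always take part in their stations, but a left player does so only if it has flagged $a'$.

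The top boxes are common to all $a'$, and are always played. Precisely, for each $(\phi,\phi')$ and each table, we tile $\Gamma\times(\Gamma\times[S])$ with $S$ top boxes whose right sides are intervals, the last coordinate being $a'$. A left label brings to the station of $a'$ the part of its list with last coordinate $a'$. An abandoned interval has length $SK_0\sigma_0$, so what a left player abandons in the top boxes does not depend on $a'$.

The lists of the right players pass through a filter of weight $\Lambda^2$. The lists of the left players pass through a filter of weight $p$, which has its own markers but \emph{the same gates} as the first-layer filter for the lists of team $a$ in station $(a,a',\phi,\phi')$. Right players have the same positions in both layers, so they already take these gates.

A right player, with seed $\phi'$, requests what it has abandoned in team $a$ in a rescue. If it withdraws, we say that it \emph{marks} $a$. The mean fraction of teams marked is $O(\Lambda^{-10})$.

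\emph{Third layer.} Between teams $a$ and $a'$, with positions as in the first layer, put the box of Claim \ref{cl:full} with width $K/\rd{\Lambda^4}$ and $K_*=2^{\Lambda^3}$. We allow $a=a'$, and then every member plays both sides. A player of team $a$ takes part if $a'=a$, or if it has flagged or marked $a'$. Relative to the width $K$, this costs $O(\Lambda^7)$ times the fraction of teams entered, plus a term of mean $O(1/\Lambda)$. The mean total is $o(1)$.

Lastly, let $H\subseteq Y$ be the set of positions that $(a,y)$ abandons in any team, either as a left player of the second layer or in the third layer. Its mean density is $2^{-\Omega(\Lambda^{0.1})}$. Indeed, the contribution of the top boxes does not depend on the team, and all other rates involved are $2^{-\Omega(\Lambda^3)}$. With seed $a$, the player requests $\pi_a^{-1}(H)$ in every team, in a further rescue. The requests are the same for all teams, so the same players withdraw from all of these rescues, and we declare them lost. Altogether a fraction $o(1)$ of the players is lost.

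The moves of a player are the pairs $(A,N)$ of everything that it takes and lists, for all $T$ with $|T|\le k$ for which it is not lost.

\begin{claim}
Any two players are connected, whichever moves they make.
\end{claim}

\begin{proof}
Two players who both enter their common box of the third layer are connected, either there or by the last rescue. This covers members of the same team. Let $u$ and $v$ lie in teams $a\ne a'$. If neither flags the other's team, then they are connected by the first layer or its rescues. So suppose that $u$ flags $a'$. Then both take part in their station of the second layer with team $a$ on the left, and they are connected unless one abandons the other. If $u$ abandons $v$, the last rescue connects them. If $v$ abandons $u$, then either its own rescue connects them or it marks $a$. In the latter case both enter the third layer.
\end{proof}

This is part (1) of Lemma \ref{lem:moves}. For part (2), we first bound the mean number $q$ of units of labels that a player requests in all of its stations. The first layer pays only for values $\kappa\le\Theta_i$. The second layer meets each value $\kappa(a,a',y,\phi')$ at most once, because $\pi_{\phi'}$ is a permutation, and it does so only when $a'$ is flagged. There, the values up to $\Theta_{i-1}$ contribute $O(\Lambda^{-10})$, and those in $(\Theta_{i-1},\Theta_i]$ contribute $o(z/p)$. The larger values were not paid for in the first layer. Adding the markers and the filters of weight $\Lambda^2$, we find that $q$ has mean at most
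\[
(1+o(1))z/p+O(\Lambda^{-2}).
\]

Let the pool $X_v$ consist of the pools of $v$ in its stations, together with the first-layer gates $(I,\cdot)$ whose second coordinate is its label. Then $|X_v|\le k^{0.55}$. These gates amount to at most $(1+o(1))p$ units. The top boxes, the other filter vertices, the third layer, and the rescues have total mean $O(\Lambda^{0.1})$. Here we use that a left player takes the gates of weight $\Lambda^2$ only for flagged teams. We now apply Claim \ref{cl:reduction}, in which $\delta=O(\Lambda^{-3})$, and return to actual sizes. The mean of $|A|$ is at most
\[
(1+\eps+o(1))(P+\Lambda|T|/P),
\]
and the mean of $|A\setminus X_v|+|N|$ is $O(\Lambda^{0.1}\sqrt k)$. Markov's inequality gives part (2). The construction has polynomially many components, each with polynomially many vertices, so $|X|=k^{O(1)}$. Lemma \ref{lem:moves} is proved.

\end{document}
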